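\documentclass[letterpaper, 11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\biw}{\boldsymbol{w}}
\newcommand{\caB}{\mathcal{B}}
\newcommand{\caH}{\mathcal{H}}
\newcommand{\caI}{\mathcal{I}}
\newcommand{\caS}{\mathcal{S}}
\newcommand{\caV}{\mathcal{V}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Sg}{\mathrm{Sg}}
\newcommand{\HOM}[1]{\textsf{HOM}(#1)}
\newcommand{\LHOM}[1]{\textsf{LHOM}(#1)}

\title{Testing Homomorphisms with a Sublinear Number of Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
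\begin{document}
\maketitle

\begin{abstract}
  Let $\caB$ be a finite relational structure.
  A tester for $\HOM{\caB}$ knows a weighted structure $\caI$ on $n$ elements and queries a map $f$ from $\caI$ to $\caB$.
  It must tell homomorphisms from maps that are $\epsilon$-far from every homomorphism.
  The structures for which $o(n)$ queries suffice were known for list homomorphisms to undirected graphs (Yoshida) and for two-element structures (Bhattacharyya and Yoshida).
  Chen, Valeriote and Yoshida asked for the general answer.

  We give the answer for every $\caB$:
  (i) If the polymorphisms of $\caB$ generate a congruence join-semidistributive variety, then $O(n^{1-\delta}/\epsilon^{\delta})$ non-adaptive queries suffice with one-sided error, where $\delta>0$ depends only on $\caB$.
  (ii) Otherwise $\Omega(n)$ queries are necessary, even for adaptive testers with two-sided error.
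  Together with the known description of the constant-query case, this extends the constant/sublinear/linear trichotomy from list $H$-homomorphisms to all finite structures.
  The sublinear class is strictly larger than the near-unanimity class, to which earlier testers were confined.
\end{abstract}

\section{Introduction}
Fix a finite relational structure $\caB$ with a finite vocabulary.
A \textit{homomorphism} from a structure $\caI$ to $\caB$ is a map between their universes that sends each tuple of each relation of $\caI$ into the corresponding relation of $\caB$.
Equivalently, it is a satisfying assignment of an instance of the constraint satisfaction problem (CSP) over $\caB$.
List homomorphisms to a graph $H$ are the special case in which $\caB$ is $H$ together with all unary relations.

We study the testing problem $\HOM{\caB}$.
The tester is given $\caI$ and weights on its $n$ elements, and it may ask for the values of a map $f$ one at a time.
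It should accept if $f$ is a homomorphism, and reject if every homomorphism differs from $f$ on a set of weight at least $\epsilon$.
Yoshida~\cite{Yos11} divided the list homomorphism problems $\LHOM{H}$ for undirected graphs into those that need a constant, a sublinear and a linear number of queries.
In particular, he showed that $o(n)$ queries suffice exactly when $H$ is a bi-arc graph.
Chen, Valeriote and Yoshida~\cite{CVY} determined the constant-query class for all structures, and posed the sublinear class as an open problem.

We solve this problem.
Call $\caB$ \textit{join-semidistributive} if it has ternary polymorphisms $d_0,\ldots,d_m$ such that
\begin{equation}\label{eq:chain}
  \begin{aligned}
    &d_0(x,y,z)=x, \qquad d_m(x,y,z)=z,\\
    &d_i(x,y,y)=d_{i+1}(x,y,y) \text{ and } d_i(x,y,x)=d_{i+1}(x,y,x) &&\text{for even } i<m,\\
    &d_i(x,x,y)=d_{i+1}(x,x,y) &&\text{for odd } i<m.
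  \end{aligned}
\end{equation}
This is a classical condition of Hobby and McKenzie~\cite{HM}.

\begin{theorem}\label{thr:main}
  $\HOM{\caB}$ is testable with a sublinear number of queries iff $\caB$ is join-semidistributive.
  More precisely:
  \begin{itemize}
  \item[(i)] If $\caB$ is join-semidistributive, then for some $\delta=\delta(\caB)>0$ there is a non-adaptive one-sided error tester with query complexity $O(n^{1-\delta}/\epsilon^{\delta})$.
  \item[(ii)] Otherwise, for some $\epsilon>0$, every tester makes $\Omega(n)$ queries, even if it is adaptive and has two-sided error, and even if $\caI$ has only $O(n)$ tuples.
  \end{itemize}
\end{theorem}

By~\cite{CVY}, a constant number of queries suffices iff $\caB$ has both a majority polymorphism and a Maltsev polymorphism.
So the trichotomy is now complete.

\begin{corollary}\label{crl:trichotomy}
  The query complexity of $\HOM{\caB}$ is constant if $\caB$ has majority and Maltsev polymorphisms.
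  It is super-constant but $n^{1-\Omega(1)}$ for all other join-semidistributive $\caB$, and it is $\Theta(n)$ for the remaining $\caB$.
\end{corollary}

In the presence of lists, the condition can be checked on pairs of elements.
The following statement covers digraphs, edge-colored graphs and hypergraphs.
An operation is \textit{conservative} if it always returns one of its arguments.

\begin{corollary}\label{crl:list}
  Let $\caH$ be a finite relational structure.
  Then $\LHOM{\caH}$ is testable with a sublinear number of queries iff, for all distinct elements $a,b$, there is a conservative polymorphism $t$ of $\caH$ with $t(a,a,b)=t(a,b,a)=a$ and $t(a,b,b)=b$.
\end{corollary}

The main contribution is part~(i) of Theorem~\ref{thr:main}.
To our knowledge, the most general earlier result of this kind assumes a near-unanimity polymorphism~\cite{BY,CVY}.
Under that assumption, a partial map with no extension to a homomorphism has a restriction of bounded size with no extension, and sampling finds such a restriction.
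Near-unanimity is moreover the exact boundary for one-sided error testers when instances may contain existentially quantified variables, which cannot be queried~\cite{CVY}.
It turns out not to be the boundary for $\HOM{\caB}$.

\begin{proposition}\label{prp:example}
  Let $\caB$ have universe $\{0,1\}^2$ and the single relation $\{(x,y,z) \mid x_1=1 \Rightarrow y_2=z_2\}$.
  Then $\caB$ is join-semidistributive and has no near-unanimity polymorphism.
\end{proposition}

Our tester queries the heavy elements and a random sample, and checks whether the answers extend to a homomorphism.
If it is likely to accept, then a small set of elements can be arranged in layers so that \textit{any few} values of $f$ outside a layer are compatible with any few values of a homomorphism further inside.
The heart of the proof is that a constant number of such layers makes \textit{all} values of $f$ outside the last layer simultaneously attainable.
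We prove this first for trees, where a counterexample would yield a relation that behaves like an AND gate, which~\eqref{eq:chain} forbids.
We then pass from trees to arbitrary instances by means of cycle consistency.
The exponent $\delta$ comes from a compactness argument, and we give no estimate for it.
For bi-arc graphs, the bound $O(\sqrt{n/\epsilon})$ of~\cite{Yos11} remains better.

\paragraph{Related works:}
Fischer et al.~\cite{FLN} tested assignments to \textsf{2SAT} with $O(\sqrt n)$ queries.
Ben-Sasson, Harsha and Raskhodnikova~\cite{BHR} proved a linear lower bound for sparse linear equations over $\bbF_2$.
Bhattacharyya and Yoshida~\cite{BY} proved one for \textsf{Horn-SAT} and classified all two-element structures.
The algebraic approach to these questions is due to~\cite{Yos11}, and a linear lower bound for structures that fail \textit{meet}-semidistributivity appears in~\cite{CVY}.
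Part~(ii) of Theorem~\ref{thr:main} combines the ideas of these papers, and we claim no new technique there.
We prove it in full because it is needed for every characteristic, and with a linear number of tuples.

Larose and Tesson~\cite{LT} conjectured that the condition~\eqref{eq:chain} places the decision problem in \textbf{NL}; see also~\cite{BBSW}.
We neither use nor prove that conjecture.
Unfolding an instance into a tree and pumping that tree is a familiar method in this area, for example in the work of Barto~\cite{Bar} and of Barto, Kozik and Willard~\cite{BKW}.
Our passage from trees to general instances relies on a theorem of Kozik~\cite{Koz}.

In the bounded-degree model, the queries go to the instance and the property is satisfiability.
There, Fei~\cite{Fei} and Yoshida~\cite{Yos26} recently showed that sublinear testability is equivalent to bounded width, and the latter paper also builds on Kozik's work.
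The boundary in our model is different, since \textsf{Horn-SAT} has bounded width.

\paragraph{Organizations:}
Section~\ref{sec:pre} fixes notation and states the algebraic results that we quote.
Section~\ref{sec:upper} derives part~(i) of Theorem~\ref{thr:main} from a repair lemma, which is proved in Sections~\ref{sec:tree} and~\ref{sec:general}.
Section~\ref{sec:lower} proves part~(ii).
Corollary~\ref{crl:list} and Proposition~\ref{prp:example} are proved in Section~\ref{sec:examples}.

\section{Preliminaries}\label{sec:pre}
For $\caS\subseteq B^V$ and $X\subseteq V$, let $\caS|_X=\{h|_X \mid h\in\caS\}$.
For $v\in V$, let $\caS|_v=\{h(v)\mid h\in\caS\}$.
The subtree of a rooted tree at a node includes that node.

\paragraph{Testing homomorphisms:}
We use the weighted model of~\cite{Yos11,CVY}.
An input is a triple $(\caI,\biw,f)$.
The universe $V$ of $\caI$ has $n$ elements, called \textit{variables}, the weights $\biw(v)\geq 0$ sum to $1$, and $f:V\to B$ is a map to the universe $B$ of $\caB$.
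Let $\dist(f,h)$ be the weight of $\{v\mid f(v)\neq h(v)\}$.
The map $f$ is \textit{$\epsilon$-far} if $\dist(f,h)\geq\epsilon$ for all homomorphisms $h$.
A \textit{tester} knows $\caI$, $\biw$ and $\epsilon$.
It accepts a homomorphism, and rejects an $\epsilon$-far map, each with probability at least $2/3$.
It has \textit{one-sided error} if it never rejects a homomorphism.
Only queries to $f$ are counted, and hidden constants may depend on $\caB$.
The problem $\LHOM{\caH}$ is $\HOM{\caH^L}$, where $\caH^L$ is $\caH$ expanded by all unary relations.

\paragraph{Polymorphisms and algebras:}
A \textit{polymorphism} of $\caB$ is a homomorphism from a finite power of $\caB$ to $\caB$.
An operation $t$ is \textit{idempotent} if $t(x,\ldots,x)=x$.
It is a \textit{near-unanimity} operation if it has arity at least three and returns $x$ whenever all arguments but at most one equal $x$.
Let $\bbB$ be the algebra on $B$ whose operations are the idempotent polymorphisms of $\caB$.
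Operations satisfying~\eqref{eq:chain} are idempotent, so they belong to $\bbB$.
We call an algebra \textit{join-semidistributive} if it has term operations satisfying~\eqref{eq:chain}.
This property passes to powers.

A \textit{subuniverse} is a subset closed under all operations, and $\Sg(a,b)$ is the smallest subuniverse containing $a$ and $b$.
In an idempotent algebra, singletons are subuniverses.
Hence a relation built from subuniverses of powers by conjunction, projection and fixing values is again a subuniverse.
We use this without comment.

\paragraph{Results from universal algebra:}
Let $\bbA$ be a finite idempotent algebra and $\caV(\bbA)$ the variety it generates.
By~\cite[Theorem~9.11]{HM}, $\bbA$ is join-semidistributive iff $\caV(\bbA)$ omits the types $1$, $2$ and $5$ of tame congruence theory.
By~\cite[Theorem~9.10]{HM}, $\caV(\bbA)$ is then congruence meet-semidistributive.
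The next two lemmas are known under this weaker hypothesis.

\begin{lemma}[\cite{JMMM}]\label{lmm:term}
  A finite idempotent join-semidistributive algebra has a $4$-ary term operation $t$ with
  \[
    t(y,x,x,x)=t(x,y,x,x)=t(x,x,y,x)=t(x,x,x,y)=t(y,y,x,x).
  \]
\end{lemma}

A \textit{walk} is a sequence $v_0,X_1,v_1,\ldots,X_m,v_m$ with $m\geq0$ and $v_{i-1},v_i\in X_i\subseteq V$.
Its \textit{joints} are the $v_i$, and its \textit{width} is the largest size of an $X_i$.
It is \textit{closed} if $v_0=v_m$.

\begin{lemma}[cycle consistency, \cite{Koz}; see also {\cite[Section~5.6]{Zhu}}]\label{lmm:cycle}
  Let $\bbA$ be a finite idempotent join-semidistributive algebra and $V$ a finite set.
  Let $L(v)$ be a nonempty subuniverse of $\bbA$ for each $v\in V$.
  Let $R_X$ be a subuniverse of $\prod_{v\in X}L(v)$ for each $X$ in a family $\mathcal{X}$ of nonempty subsets of $V$.
  Suppose that for every closed walk with $m\geq1$ and all $X_i\in\mathcal X$, and every $a\in L(v_0)$, there are $h_i\in R_{X_i}$ such that $h_1(v_0)=h_m(v_m)=a$ and $h_i(v_i)=h_{i+1}(v_i)$ for $1\le i<m$.
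  Then some $h\in\prod_{v\in V}L(v)$ satisfies $h|_X\in R_X$ for all $X\in\mathcal X$.
\end{lemma}

Closed walks with $m=1$ express the usual requirement that each $R_X$ be subdirect.

If $\caV(\bbA)$ admits type $1$, $2$ or $5$, then some quotient of a subalgebra of $\bbA$ is term equivalent to a two-element set, to the idempotent reduct of a simple module, or to a two-element semilattice.
We use this result in the following form.

\begin{lemma}[\cite{Val,Sze}; see also {\cite[Section~2]{DFV}}]\label{lmm:divisor}
  Let $\bbA$ be a finite idempotent algebra that is not join-semidistributive.
  Then there is a homomorphism $\pi$ from a subalgebra of $\bbA$ onto an algebra $\bbQ$ with universe $Q$ for which one of the following holds.
  \begin{itemize}
  \item[(a)] $Q=\{0,1\}$, and $T=\{(x,y,z)\mid x\wedge y\Rightarrow z\}$ is a subuniverse of $\bbQ^3$.
  \item[(b)] $Q$ is a nonzero vector space over a prime field $\bbF_p$, and $T=\{(x,y,z)\mid x+y=z\}$ is a subuniverse of $\bbQ^3$.
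  \end{itemize}
\end{lemma}

\section{Structures Testable with a Sublinear Number of Queries}\label{sec:upper}
The goal of this section is the ``if'' direction of Theorem~\ref{thr:main}.

\begin{lemma}\label{lmm:upper}
  If $\caB$ is join-semidistributive, then for some $\delta>0$ the problem $\HOM{\caB}$ has a non-adaptive one-sided error tester that makes at most $7n^{1-\delta}/\epsilon^{\delta}$ queries.
\end{lemma}

Let $r\geq 1$ bound the arities of the relations of $\caB$.
A set $\caS\subseteq B^V$ is \textit{$r$-local} if it contains every $h\in B^V$ such that $h|_X\in\caS|_X$ for all $X$ with $|X|\leq r$.

\begin{definition}
  Let $\caS\subseteq B^V$ and $f:V\to B$.
  A \textit{$(k,\ell)$-buffer} for $(\caS,f)$ is a chain $\emptyset=D_0\subseteq D_1\subseteq\cdots\subseteq D_\ell\subseteq V$ with the following property.
  For all $0\le i<\ell$, all $X\subseteq V$ with $|X|\leq k$ and all $g\in\caS$, there is $h\in\caS$ such that
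  \[
    h=g \text{ on } X\cap D_i,\qquad h=f \text{ on } X\setminus D_{i+1},\qquad h(v)\in\{f(v),g(v)\}\text{ for all } v\in X.
  \]
  We call such an $h$ an \textit{$i$-mix} of $g$ on $X$.
\end{definition}

The next lemma is proved in Section~\ref{sec:general}.

\begin{lemma}[repair lemma]\label{lmm:repair}
  If $\bbB$ is join-semidistributive, then there is $\ell=\ell(\bbB)$ for which the following holds.
  Let $\caS$ be a nonempty $r$-local subuniverse of $\bbB^V$, and let $D_0,\ldots,D_\ell$ be a $(4r,\ell)$-buffer for $(\caS,f)$.
  Then some member of $\caS$ agrees with $f$ on $V\setminus D_\ell$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lmm:upper}]
  Put $k=4r$ and $\Lambda=\ell(k+1)$.
  For $0<p\leq 1/2$, let $u_0=0$, and for $0\le j<\Lambda$ let
  \[
    N_j=(1+|B|u_j)^k,\qquad p_j=\frac{p}{\Lambda N_j},\qquad m_j=\left\lceil \frac{6\Lambda N_j}{p_j^k}\right\rceil,\qquad u_{j+1}=u_j+kN_jm_j.
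  \]
  Each of these steps is polynomial, so there is a constant $C$ with $u_\Lambda\leq p^{-C}$ for all $p\leq 1/2$.
  Set $\delta=1/(C+1)$ and $p=(\epsilon n)^{-\delta}$.
  If $p>1/2$, we query all of $f$, at a cost of $n<2pn$.
  Otherwise we run Algorithm~\ref{alg:tester}.

  \begin{algorithm}
    \caption{$\HOM{\caB}$ tester for a join-semidistributive structure $\caB$}
    \label{alg:tester}
    \begin{algorithmic}[1]
      \STATE Let $W=\{v\in V\mid \biw(v)\geq\epsilon p^{C}\}$.
      \STATE Form $P$ by including each variable independently with probability $p$.
      \IF{$|P|>6pn$}
      \STATE Accept without any query. \label{line:abort}
      \ENDIF
      \STATE Query $f$ on $W\cup P$. Accept iff some homomorphism agrees with all the answers.
    \end{algorithmic}
  \end{algorithm}

  We have $|W|\leq p^{-C}/\epsilon=pn$, so there are at most $7pn=7n^{1-\delta}/\epsilon^\delta$ queries.
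  A homomorphism is always accepted.
  Line~\ref{line:abort} is executed with probability at most $1/6$.

  Let $f$ be $\epsilon$-far.
  For $Z\subseteq V$, let $\caS[Z]$ be the set of homomorphisms that agree with $f$ on $Z$.
  This is an $r$-local subuniverse of $\bbB^V$, possibly empty.
  It remains to show that $\caS[W\cup P]=\emptyset$ with probability at least $5/6$.

  For each $j<\Lambda$, take $N_j$ independent \textit{samples of level $j$}, each of which includes each variable independently with probability $p_j$.
  Their union over all levels includes the variables independently, each with probability at most $\sum_jN_jp_j=p$.
  So we may couple the samples with $P$ in such a way that they are all contained in $P$.

  The following process is used only in the analysis.
  Start with $Z=W$ and $E_0=\cdots=E_\Lambda=\emptyset$.
  An \textit{obstruction} is a triple $(j,\alpha,Y)$ such that
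  \begin{itemize}
  \item $0\le j<\Lambda$, and $\alpha$ is a map from a subset of $E_j$ of size at most $k$ to $B$;
  \item $Y\subseteq V\setminus E_{j+1}$ and $|Y|\leq k$;
  \item $\alpha$ extends to a member of $\caS[Z]$, but not to a member of $\caS[Z\cup Y]$.
  \end{itemize}
  While an obstruction exists, choose one, \textit{charge} $Y$ to the pair $(j,\alpha)$, and add $Y$ to each of $E_{j+1},\ldots,E_\Lambda$.
  If $Y$ is the $m_j$-th set charged to this pair, reveal an unused sample of level $j$ and add it to $Z$.
  If that sample contains none of the $m_j$ sets, the process \textit{fails} and stops.

  Each $Y$ is nonempty, so the process terminates.
  The sets $E_j$ stay nested, and the sets charged to one pair are disjoint.
  After a successful sample, $\alpha$ no longer extends to a member of $\caS[Z]$, so $(j,\alpha)$ is never charged again.
  By induction on $j$, we therefore always have $|E_j|\leq u_j$, and at most $N_j$ pairs $(j,\alpha)$ are ever charged.
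  In particular, we do not run out of samples.
  Given the past, a sample of level $j$ causes failure with probability at most $(1-p_j^k)^{m_j}\leq 1/(6\Lambda N_j)$.
  Thus the process fails with probability at most $1/6$.

  Suppose that it ends without failure and that $\caS[Z]\neq\emptyset$.
  We claim that the sets $D_i=E_{i(k+1)}$ form a $(k,\ell)$-buffer for $(\caS[Z],f)$.
  Given $i$, $X$ and $g$, choose $j$ with $i(k+1)\leq j<(i+1)(k+1)$ such that $X$ misses $E_{j+1}\setminus E_j$.
  This is possible because $|X|\le k$.
  The triple $(j,\,g|_{X\cap E_j},\,X\setminus E_{j+1})$ is not an obstruction, and this gives an $i$-mix of $g$ on $X$.

  By Lemma~\ref{lmm:repair}, some homomorphism $h$ differs from $f$ only on $E_\Lambda\setminus W$.
  This set has at most $p^{-C}$ elements, each of weight less than $\epsilon p^C$.
  So $\dist(f,h)<\epsilon$, a contradiction.
  Hence $\caS[Z]=\emptyset$ unless the process fails.
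  Since $Z\subseteq W\cup P$, the proof is complete.
\end{proof}

\section{Repairing Assignments on Trees}\label{sec:tree}
Throughout this section, $\bbA$ is a finite idempotent join-semidistributive algebra with universe $A$.
We prove a version of the repair lemma for trees of arbitrary degree.

\begin{definition}
  A \textit{tree system} over $\bbA$ is a finite rooted tree with the following data.
  Each node $t$ has a subuniverse $C_t$ of $\bbA$ and a \textit{base value} $b_t\in C_t$.
  Each non-leaf $t$ has a subuniverse $R_t$ of $C_t\times\prod_{t'}C_{t'}$, where $t'$ ranges over the children of $t$, and $R_t$ contains the tuple of base values.
  A \textit{solution} gives each node $t$ a value in $C_t$ and satisfies every $R_t$.
  The system is \textit{flexible} if, for every non-leaf $t$, every $a\in C_t$ and every child $t'$, some tuple of $R_t$ has $a$ at $t$ and $b_{t'}$ at $t'$.
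\end{definition}

\begin{lemma}\label{lmm:tree}
  There is $s=s(\bbA)\geq1$ such that, in every flexible tree system over $\bbA$, each value in $C_{\mathrm{root}}$ extends to a solution that gives all nodes of depth $s$ their base values.
\end{lemma}

We begin with the algebraic obstacle to a counterexample.
If membership in $K$ is read as ``true'', it says that no relation can act as an AND gate with output in the first coordinate.

\begin{lemma}\label{lmm:gate}
  Let $R$ be a subuniverse of $\bbA^3$, and let $K\subseteq A$ satisfy
  \begin{equation}\label{eq:closed}
    (z,x,y)\in R \text{ and } x,y\in K \quad\Longrightarrow\quad z\in K.
  \end{equation}
  If $b\in K$ and $(b,b,b),(c,c,b),(c,b,c)\in R$, then $c\in K$.
\end{lemma}
\begin{proof}
  Call a pair $(b,c)$ \textit{bad} if $b\in K$, $c\notin K$ and the three displayed triples lie in $R$.
  Suppose that a bad pair exists, and choose one for which $E=\Sg(b,c)$ is smallest.
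  Applying binary terms to $(b,b,b)$ and one of the other two triples gives
  \begin{equation}\label{eq:unit}
    (a,a,b),(a,b,a)\in R\qquad\text{for all } a\in E.
  \end{equation}
  So for each $a\in E\setminus K$ the pair $(b,a)$ is bad, and $\Sg(b,a)=E$ by minimality.

  \textit{Step 1: every pair in $(E\cap K)\times(E\setminus K)$ is bad and generates $E$.}
  Let $t$ be the term of Lemma~\ref{lmm:term}.
  For $I\subseteq\{1,2,3,4\}$, let $t_I$ be its value with $c$ in the positions of $I$ and $b$ elsewhere.
  For disjoint $I$ and $J$, apply $t$ with $(c,c,b)$ in the positions of $I$, with $(c,b,c)$ in those of $J$, and with $(b,b,b)$ elsewhere.
  This gives $(t_{I\cup J},t_I,t_J)\in R$.
  The elements $t_{\{1\}},\ldots,t_{\{4\}},t_{\{1,2\}}$ all equal some $c'\in E$, so $(c',c',c')\in R$.
  If $c'\in K$, then~\eqref{eq:closed} gives $t_{\{1,2,3\}}\in K$ and then $c=t_{\{1,2,3,4\}}\in K$.
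  Thus $c'\notin K$, so $\Sg(b,c')=E$, and hence $(a,a,a)\in R$ for all $a\in E$.

  Now let $a\in E\setminus K$.
  The subuniverse $\{e\mid (a,a,e)\in R\}$ contains $b$ and $a$, so it contains $E$.
  The same holds for $\{e\mid (a,e,a)\in R\}$.
  Therefore $(e,a)$ is bad for every $e\in E\cap K$, and it generates $E$ by minimality.

  \textit{Step 2: linking.}
  For $z,z'\in E$, write $z\sim z'$ if there are $x,y\in E$ with $(z,x,y),(z',x,y)\in R$.
  This relation is a subuniverse of $\bbA^2$, and it is reflexive on $E$ by~\eqref{eq:unit}.
  Applying $d_i$ to $(z,z,b),(z,b,z),(b,b,b)$ gives
  \begin{equation}\label{eq:di}
    \bigl(d_i(z,z,b),\ d_i(z,b,b),\ d_i(b,z,b)\bigr)\in R\qquad\text{for all } z\in E \text{ and all } i.
  \end{equation}
  Since $d_0(c,c,b)=c$ and $d_m(c,c,b)=b$, there is $i$ with $d_i(c,c,b)\notin K$ and $d_{i+1}(c,c,b)\in K$.
  By~\eqref{eq:chain} this $i$ is even, so the last two entries in~\eqref{eq:di} are the same for $i$ and $i+1$.
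  Thus $d_i(c,c,b)\sim d_{i+1}(c,c,b)$.
  By Step~1, we may replace $(b,c)$ with $(d_{i+1}(c,c,b),d_i(c,c,b))$.
  The set $E$ is unchanged, \eqref{eq:unit} and~\eqref{eq:di} hold for the new pair, and now $c\sim b$.
  As $b\sim b$ and $E=\Sg(b,c)$, we get $z\sim b$ for all $z\in E$.

  \textit{Step 3: $d_i(z,z,b)\in K$ for all $z\in E$ and all $i$.}
  We use downward induction on $i$.
  The case $i=m$ is clear, and for odd $i$ the step from $i+1$ to $i$ is an identity in~\eqref{eq:chain}.
  Let $i$ be even and $z\in E$.
  Choose $x,y\in E$ with $(z,x,y),(b,x,y)\in R$.
  Apply $d_{i+1}$ to these two triples, in either order, followed by $(b,b,b)$.
  Both results have the last two entries $d_{i+1}(x,x,b)$ and $d_{i+1}(y,y,b)$, which lie in $K$.
  By~\eqref{eq:closed}, their first entries $d_{i+1}(z,b,b)$ and $d_{i+1}(b,z,b)$ lie in $K$.
  These equal $d_i(z,b,b)$ and $d_i(b,z,b)$, so~\eqref{eq:di} and~\eqref{eq:closed} give $d_i(z,z,b)\in K$.

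  Taking $i=0$ and $z=c$ gives $c\in K$, a contradiction.
\end{proof}

Next we consider complete binary trees, whose nodes we identify with finite binary strings.

\begin{definition}
  A \textit{trap} of height $H\in\mathbb N\cup\{\infty\}$ consists of an element $c\in A$, base values $b_\sigma\in A$ for $|\sigma|\leq H$, and subuniverses $R_\sigma$ of $\bbA^3$ for $|\sigma|<H$.
  Each $R_\sigma$ is a constraint on $(\sigma,\sigma0,\sigma1)$ and contains $(b_\sigma,b_{\sigma0},b_{\sigma1})$.
  We require the following.
  \begin{itemize}
  \item[(T1)] For no finite $d\leq H$ is there an assignment with $c$ at the root and base values at depth $d$ that satisfies all $R_\tau$ with $|\tau|<d$.
  \item[(T2)] For each $\sigma$ with $|\sigma|<H$, some assignment has $c$ at the root, has base values at all nodes of depth $|\sigma|+1$ other than $\sigma0$ and $\sigma1$, and satisfies all $R_\tau$ with $|\tau|\leq|\sigma|$ and $\tau\neq\sigma$.
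  \end{itemize}
\end{definition}

For finite $H$ it suffices to check (T1) for $d=H$, because an assignment can be continued downward by base values.

\begin{lemma}\label{lmm:trap}
  There is a finite $H\geq 1$ such that no trap has height $H$.
\end{lemma}
\begin{proof}
  There are finitely many traps of each finite height, and a truncation of a trap is a trap.
  If the lemma fails, K\H{o}nig's lemma therefore gives a trap of infinite height.

  Call an assignment \textit{finitary} if all but finitely many nodes get their base values.
  Let $K_\sigma$ be the set of values at $\sigma$ of the finitary solutions of the subtree at $\sigma$.
  Then $b_\sigma\in K_\sigma$, and $c\notin K_{\mathrm{root}}$ by (T1).
  If $(z,x,y)\in R_\sigma$ with $x\in K_{\sigma0}$ and $y\in K_{\sigma1}$, then $z\in K_\sigma$.

  Let $\omega$ be an infinite branch, and call the siblings of its nodes \textit{side nodes}.
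  Apply (T2) to the node of $\omega$ at depth $d$.
  We obtain values for the nodes of $\omega$ and the side nodes down to depth $d$, such that the root gets $c$, the constraints among these nodes hold, and each side node $\tau$ gets a value in $K_\tau$.
  By K\H{o}nig's lemma, there are such values for all depths simultaneously.
  Extend them by a finitary solution of the subtree at each side node.
  The result is a solution $\varphi_\omega$ of the whole tree.
  For every $\sigma$ on $\omega$ we have $\varphi_\omega(\sigma)\notin K_\sigma$, since otherwise we could move up the branch and conclude that $c\in K_{\mathrm{root}}$.

  The \textit{$\omega$-color} of a node $\sigma$ on $\omega$ is $(K_\sigma,b_\sigma,\varphi_\omega(\sigma))$.
  For each $\omega$, select an $\omega$-color that occurs infinitely often, and a node of $\omega$ with that color.
  There are uncountably many branches and only countably many possible selections.
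  So two distinct branches $\omega$ and $\omega'$ select the same color $(K,b,c')$ and the same node $\sigma$.
  Note that $b\in K$ and $c'\notin K$.

  Choose $\tau$ on $\omega$ but not on $\omega'$, with $\omega$-color $(K,b,c')$, so deep that $\varphi_{\omega'}(\tau)=b_\tau=b$.
  This is possible because $\omega$ enters the subtree at a side node of $\omega'$, where $\varphi_{\omega'}$ is finitary.
  Choose $\tau'$ on $\omega'$ symmetrically.
  Delete the proper descendants of $\tau$ and $\tau'$ from the subtree at $\sigma$.
  Let $R$ be the set of triples $(\varphi(\sigma),\varphi(\tau),\varphi(\tau'))$, where $\varphi$ ranges over the finitary solutions of what remains.
  By idempotence, $R$ is a subuniverse of $\bbA^3$.
  The base values, $\varphi_\omega$ and $\varphi_{\omega'}$ show that $R$ contains $(b,b,b)$, $(c',c',b)$ and $(c',b,c')$, respectively.
  Since $K_\sigma=K_\tau=K_{\tau'}=K$, condition~\eqref{eq:closed} holds.
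  This contradicts Lemma~\ref{lmm:gate}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lmm:tree}]
  Take $H$ from Lemma~\ref{lmm:trap}.
  Let $\lambda_j=(|A|+1)^{H-j}$ and $s=\lambda_0$.
  Fix a flexible tree system, and write $T_t$ for the subtree at $t$.
  For $e\geq\mathrm{depth}(t)$, let $X_t(e)$ be the set of values at $t$ of those solutions of $T_t$ that have base values at all nodes of depth $e$.
  Depth is always measured from the root of the whole tree.
  We have $b_t\in X_t(e)\subseteq X_t(e+1)$, and we must show that $X_{\mathrm{root}}(s)=C_{\mathrm{root}}$.

  \textit{Selecting generations.}
  We define antichains of nodes, called generations $0,\ldots,H$, and a set $K_t$ for each of their nodes.
  Generation $0$ consists of the root.
  Let $t$ be a node of depth $d$ in generation $j<H$.
  Among the nested nonempty sets $X_t(d+i\lambda_{j+1})$ with $1\leq i\leq|A|+1$, two consecutive ones coincide.
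  So there is $e>d$ with $e+\lambda_{j+1}\leq d+\lambda_j$ and $X_t(e)=X_t(e+\lambda_{j+1})$.
  Let $K_t=X_t(e)$, and call the descendants of $t$ at depth $e$ its \textit{successors}.
  Generation $j+1$ consists of all successors of the nodes in generation $j$.
  For $t$ in generation $H$, let $K_t=\{b_t\}$.
  For $t$ in any generation $j$, we then have
  \begin{equation}\label{eq:window}
    b_t\in K_t\subseteq X_t(\mathrm{depth}(t)+\lambda_j).
  \end{equation}
  A node $t$ in a generation $j<H$ has the following properties.
  \begin{itemize}
  \item[(a)] Each $a\in K_t$ extends to a solution of $T_t$ with base values at all successors of $t$ and their descendants.
  \item[(b)] If a solution of $T_t$ has a value in $K_{t'}$ at every successor $t'$, then its value at $t$ is in $K_t$.
  \item[(c)] For each $a\in C_t$ and each successor $t'$, some solution of $T_t$ has $a$ at $t$ and $b_{t'}$ at $t'$.
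  \end{itemize}
  Property~(a) is the definition of $K_t$.
  For~(b), use~\eqref{eq:window} to change the solution below each successor so that it has base values at depth $e+\lambda_{j+1}$.
  For~(c), use flexibility to give the base value to the child of $t$ in the direction of $t'$, and continue below that child with base values.
  The values of the other children extend downward by flexibility.

  \textit{Pruning.}
  By~\eqref{eq:window} it suffices to prove $K_{\mathrm{root}}=C_{\mathrm{root}}$.
  Suppose that $c\in C_{\mathrm{root}}\setminus K_{\mathrm{root}}$.
  Call a subset $Q$ of a generation \textit{blocking} if no solution has $c$ at the root and a value in $K_t$ at every $t\in Q$.
  The empty set is not blocking, by flexibility, while $Q_0=\{\mathrm{root}\}$ is.
  If $Q_j$ is blocking and $j<H$, then by~(b) so is the set of all successors of its nodes.
  Let $Q_{j+1}$ be a minimal blocking subset of that set.

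  Let $j<H$ and $t\in Q_j$.
  By the minimality of $Q_j$ and by~(a), there is a solution $\psi_t$ with $c$ at the root that has base values at all successors of the nodes in $Q_j\setminus\{t\}$, and at their descendants.
  It follows that $t$ has at least two successors in $Q_{j+1}$.
  Otherwise, after changing $\psi_t$ below $t$ by~(c) if necessary, we would have base values on all of the blocking set $Q_{j+1}$.

  \textit{Finding a trap.}
  We can now choose nodes $t_\sigma\in Q_{|\sigma|}$ for $|\sigma|\leq H$ such that $t_{\sigma0}$ and $t_{\sigma1}$ are distinct successors of $t_\sigma$.
  Put $b_\sigma=b_{t_\sigma}$.
  For $|\sigma|<H$, let $F_\sigma$ be the set of nodes of $Q_H$ that lie in $T_{t_\sigma}$ but in neither $T_{t_{\sigma0}}$ nor $T_{t_{\sigma1}}$.
  Let $R_\sigma$ be the set of triples of values at $(t_\sigma,t_{\sigma0},t_{\sigma1})$ of the solutions of $T_{t_\sigma}$ that have base values on $F_\sigma$.
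  This is a subuniverse, and it contains the base triple.

  Suppose that an assignment violated (T1) for $d=H$.
  Gluing the solutions that witness its triples would give a solution with $c$ at the root and base values on all of $Q_H$, which is impossible.
  For (T2), fix $\sigma$ and give each $\tau$ the value $\psi_{t_\sigma}(t_\tau)$.
  The nodes of depth $|\sigma|+1$ other than $\sigma0$ and $\sigma1$ get their base values.
  If $|\tau|\leq|\sigma|$ and $\tau\neq\sigma$, then $F_\tau$ is disjoint from $T_{t_\sigma}$.
  So $\psi_{t_\sigma}$ has base values on $F_\tau$, and $R_\tau$ is satisfied.
  We have built a trap of height $H$, a contradiction.
\end{proof}

\section{Repairing Assignments on General Instances}\label{sec:general}
We now prove Lemma~\ref{lmm:repair}, with $s=s(\bbB^2)$ from Lemma~\ref{lmm:tree} and $\ell=2s+2$.
Fix $\caS$, $f$ and a $(4r,\ell)$-buffer as in its statement, and let $U=V\setminus D_1$.
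Taking a $0$-mix of any member of $\caS$ shows that
\begin{equation}\label{eq:local}
  f|_X\in\caS|_X\qquad\text{whenever } X\subseteq U \text{ and } |X|\leq 4r.
\end{equation}

We will construct lists that satisfy the hypothesis of Lemma~\ref{lmm:cycle}.
The following objects record the reasons why a value may have to be removed from a list.

A \textit{thread} is a finite object, defined recursively.
Start with a walk $v_0,X_1,\ldots,X_m,v_m$ of width at most $2r$ that uses only variables of $U$, and unfold it into labelled vertices.
For each $i$ there is a \textit{joint} $z_i$ labelled $v_i$.
For each $i\geq1$ and each $v\in X_i\setminus\{v_{i-1},v_i\}$ there is a new \textit{side vertex} labelled $v$.
The $i$-th \textit{block} consists of $z_{i-1}$, $z_i$ and the side vertices made from $X_i$.
The \textit{ends} of the thread are $z_0$ and $z_m$, which coincide if $m=0$.
To each joint or side vertex $z$ we attach a finite, possibly empty, set of \textit{loops}.
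A loop at $z$ is a thread on new vertices, both of whose ends have the same label as $z$.

A \textit{realization} of a thread assigns values to all its vertices, including those of its loops at every level of nesting, subject to the following conditions.
\begin{itemize}
\item[(R1)] A vertex labelled $v$ has a value in $\caS|_v$. The values on each block are read off, by labels, from a single member of $\caS$.
\item[(R2)] Both ends of a loop at $z$ have the same value as $z$.
\item[(R3)] A vertex with a label $v\notin D_\ell$ has the value $f(v)$.
\end{itemize}
The realizations of a thread form a subuniverse of a power of $\bbB$.
By~\eqref{eq:local}, reading all values off $f$ gives a realization.

\begin{lemma}\label{lmm:thread}
  Let $T$ be a thread whose ends are labelled $u$ and $u'$, and let $g\in\caS$ agree with $f$ on $\{u,u'\}\setminus D_2$.
  Then $T$ has a realization with the values $g(u)$ and $g(u')$ at its ends.
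\end{lemma}
\begin{proof}
  \textit{Cutting a thread.}
  We first explain how to \textit{cut} a thread at a set $D\subseteq V$.
  Consider the joints of its underlying walk.
  If some of them have labels outside $D$, let $z_i$ and $z_j$ be the first and the last of these.
  The part from $z_i$ to $z_j$, with all loops attached to its vertices, including the loops at $z_i$ and $z_j$, is a thread that we call an \textit{offshoot}.
  The remaining joints and blocks of the walk are \textit{inner}.
  If all joints have labels in $D$, then all joints and blocks of the walk are inner.
  A side vertex of an inner block is inner if its label is in $D$.
  Otherwise it forms, together with its loops, an offshoot with $m=0$.
  Finally, we cut each loop at an inner vertex in the same way.
  Note that the ends of such a loop are inner.
  All inner vertices have labels in $D$, and all ends of offshoots have labels outside $D$.

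  For each offshoot that runs from $z_i$ to $z_j$ along one of the cut walks, form a \textit{cluster} from $z_i$, $z_j$ and the at most two inner blocks that contain one of them.
  Every other inner block is a cluster by itself.
  A cluster has at most $4r$ labels, and each of its vertices is inner or an end of an offshoot.
  The ends of any one offshoot lie in a common cluster and in no other cluster.

  A \textit{filling} of the cut assigns values to the inner vertices and to the ends of the offshoots.
  It must satisfy (R1) for the inner vertices and inner blocks, and (R2) for the loops at inner vertices.

  \textit{The tree system.}
  We build a tree system over $\bbB^2$ whose nodes are threads, with $T$ as the root.
  A node $t$ of depth $d<s$ is cut at $D_{2d+3}$, and its children are the offshoots.
  Nodes of depth $s$ are leaves.
  If $t$ has depth $d$ and its ends are labelled $v$ and $v'$, put
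  \[
    b_t=(f(v),f(v')),\qquad C_t=\{(h(v),h(v'))\mid h\in\caS,\ h=f \text{ on }\{v,v'\}\setminus D_{2d+2}\}.
  \]
  Let $R_t$ consist of those tuples in $C_t\times\prod_{t'}C_{t'}$ that some filling induces on the ends of $t$ and the ends of its children $t'$.
  These sets are subuniverses, and they contain the base values by~\eqref{eq:local}.

  We check flexibility.
  Let $t$ have depth $d<s$ and put $i=2d+2$.
  Let $a\in C_t$ be witnessed by $h\in\caS$, and let $t'$ be a child of $t$.
  Take an $i$-mix $h'$ of $h$ on the labels of the ends of $t$ and $t'$.
  Then $h'$ agrees with $h$ on the labels of the ends of $t$, because $h=f$ on those that lie outside $D_i$.
  It agrees with $f$ on the labels of the ends of $t'$, because these lie outside $D_{i+1}$.

  Read the values of the inner vertices off $h'$.
  On each cluster, read the values off an $(i+1)$-mix of $h'$ on the labels of that cluster; such a mix exists since $i+1<\ell$.
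  These prescriptions are consistent, as inner vertices have labels in $D_{i+1}$ and every other assigned vertex lies in exactly one cluster.
  So they define a filling.
  The ends of each child $t''$ get their values from a single mix, which agrees with $f$ on the labels of the cluster outside $D_{i+2}$.
  Hence they get a pair in $C_{t''}$.
  Wherever $h'$ agrees with $f$ on a cluster, so does the mix.
  Thus the ends of $t'$ get $b_{t'}$.
  An end of $t$ is either inner or has a label outside $D_{i+1}$, where $h'=f$.
  In both cases it gets its value under $h'$, so the ends of $t$ get $a$.
  This proves flexibility.

  \textit{Assembling a realization.}
  The pair $(g(u),g(u'))$ lies in $C_T$.
  By Lemma~\ref{lmm:tree}, it extends to a solution with base values at depth $s$.
  For each non-leaf $t$, take a filling that witnesses the tuple of $R_t$ used by this solution.
  For a leaf $t$ of depth less than $s$, the cut has no offshoots, and we read a filling off a member of $\caS$ that witnesses the value of $t$.
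  On each thread of depth $s$, read all values off $f$.
  These assignments overlap only in the ends of nodes, where they agree.
  Every vertex and every block of $T$ is inner for some node or belongs to a thread of depth $s$.
  So (R1) and (R2) hold.
  Inner vertices have labels in $D_{2s+1}\subseteq D_\ell$, so (R3) holds as well.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lmm:repair}]
  For $v\in D_1$, let $L(v)=\caS|_v$.
  For $v\in U$, let $L(v)$ be the set of all $a\in B$ such that every thread with both ends labelled $v$ has a realization with the value $a$ at both ends.
  Each $L(v)$ is a subuniverse contained in $\caS|_v$.
  For $v\in U$ we have $f(v)\in L(v)$.
  For $v\notin D_\ell$ we have $L(v)=\{f(v)\}$, by (R3).
  By Lemma~\ref{lmm:thread}, $L(v)=\caS|_v$ for all $v\in D_2$.

  Say that $h\in\caS$ \textit{fits} $X$ if $h(v)\in L(v)$ for all $v\in X$.
  A walk \textit{connects} $a_0$ to $a_m$ if there are values $a_i\in L(v_i)$ and members $h_i\in\caS$ such that $h_i$ fits $X_i$, $h_i(v_{i-1})=a_{i-1}$ and $h_i(v_i)=a_i$.
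  We record three facts.
  \begin{itemize}
  \item[(F1)] A $1$-mix on $X$ fits $X$.
  \item[(F2)] A closed walk in $U$ of width at most $2r$ that starts at $v$ connects each $a\in L(v)$ to itself.
  \item[(F3)] A walk in $U$ of width at most $2r$ from $u$ to $u'$ connects $g(u)$ to $g(u')$, whenever $g\in\caS$ agrees with $f$ on $\{u,u'\}\setminus D_2$.
  \end{itemize}
  Fact (F1) holds because $L(v)=\caS|_v$ on $D_2$ and $f(v)\in L(v)$ outside $D_2$.
  For the other two, choose for each $v\in U$ and each $a\notin L(v)$ a thread that excludes $a$ from $L(v)$.
  Unfold the walk, and attach copies of the threads chosen for $v$ as loops at every vertex labelled $v$.
  In any realization of the resulting thread, the vertices of the walk take values in their lists.
  Now (F2) follows from the definition of $L(v)$, and (F3) follows from Lemma~\ref{lmm:thread}.

  Next, consider a walk of width at most $r$ whose first and last joints are in $U$, but which may use variables of $D_1$.
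  Its \textit{contraction} replaces each stretch $v_i,X_{i+1},\ldots,X_j,v_j$ between consecutive joints in $U$ by the single step
  \[
    v_i,\ (X_{i+1}\cup X_j)\cap U,\ v_j.
  \]
  The contraction is a walk in $U$ of width at most $2r$.
  We claim that the original walk connects every pair that its contraction connects.
  Indeed, let $h$ witness a contracted step.
  Then $h$ fits $X_{i+1}$ and $X_j$, since the lists on $D_1$ impose no restriction on members of $\caS$.
  For each set strictly between these two, use a $1$-mix of $h$ on that set.
  It fits by (F1), and it agrees with $h$ on the two adjacent joints, which lie in $D_1$.

  We can now show that every closed walk $v_0,X_1,\ldots,X_m,v_m$ of width at most $r$ connects each $a\in L(v_0)$ to itself.
  If $v_0\in U$, contract the walk and apply (F2).
  Otherwise, choose $g\in\caS$ with $g(v_0)=a$.
  If all joints lie in $D_1$, use a $1$-mix of $g$ on each $X_i$.
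  If not, let $v_i$ and $v_j$ be the first and the last joint in $U$, so that $1\leq i\leq j<m$.
  Let $h$ be a $1$-mix of $g$ on $X_i\cup X_{j+1}$, and use $h$ for both $X_i$ and $X_{j+1}$.
  For each set before $X_i$ or after $X_{j+1}$, use a $1$-mix of $g$ on that set.
  All these mixes agree with $g$ on the adjacent joints that lie in $D_1$.
  The part of the walk from $v_i$ to $v_j$ connects $h(v_i)$ to $h(v_j)$, by contraction and (F3).

  Lemma~\ref{lmm:cycle} therefore applies to the relations $R_X=\caS|_X\cap\prod_{v\in X}L(v)$ with $1\leq|X|\leq r$.
  It gives a map $h$ with $h(v)\in L(v)$ for all $v$, and $h|_X\in\caS|_X$ whenever $|X|\leq r$.
  Since $\caS$ is $r$-local, $h\in\caS$.
  Since $L(v)=\{f(v)\}$ outside $D_\ell$, the maps $h$ and $f$ agree there.
\end{proof}

\section{Structures Not Testable with a Sublinear Number of Queries}\label{sec:lower}
We turn to the ``only if'' direction of Theorem~\ref{thr:main}.

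\begin{lemma}\label{lmm:lower}
  If $\caB$ is not join-semidistributive, then for some $\epsilon>0$ every tester for $\HOM{\caB}$ makes $\Omega(n)$ queries, even on structures with $O(n)$ tuples.
\end{lemma}

As in~\cite{BHR}, we hide a single violated check in a random sparse code.
We write $|y|$ for the number of nonzero entries of a vector $y$, and $e_i$ for the $i$-th unit vector.

\begin{lemma}\label{lmm:matrix}
  For each prime $p$ there are constants $\Delta\geq1$ and $\gamma>0$ such that, for all large $m$, some matrix $M$ over $\bbF_p$ with $m$ rows and $N\leq 20pm$ columns has the following properties.
  \begin{itemize}
  \item[(M1)] Each row has at most $\Delta$ nonzero entries.
  \item[(M2)] For each nonempty set $X$ of at most $\gamma m$ columns, at least two rows have exactly one nonzero entry in $X$.
  \item[(M3)] If $y\in\bbF_p^m$ and $|y|\geq m/20$, then $|yM|>m$.
  \end{itemize}
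\end{lemma}
\begin{proof}
  Take $N_0=20pm$ independent columns.
  Each is the sum of $41$ independent \textit{draws} $ae_i$, where the scalar $a\neq0$ and the row $i$ are uniform.

  Let $|y|=\rho m$ with $\rho\geq1/20$.
  By averaging over the characters of $\bbF_p$, a column is orthogonal to $y$ with probability
  \[
    \frac1p+\Bigl(1-\frac1p\Bigr)\Bigl(1-\frac{\rho p}{p-1}\Bigr)^{41}\leq\frac12+0.95^{41}<\frac23.
  \]
  By Hoeffding's inequality and a union bound, all such $y$ satisfy $|yM|>N_0/6$, except with probability $p^me^{-N_0/18}=o(1)$.

  Among the $41x$ draws of $x$ fixed columns, the probability that at least $10x$ draws repeat an earlier row is at most $2^{41x}(41x/m)^{10x}$.
  If $\gamma$ is small enough, then
  \[
    \sum_{1\leq x\leq\gamma m}(eN_0/x)^x\,2^{41x}(41x/m)^{10x}<1/10.
  \]
  With fewer than $10x$ repeats, at least $21x$ rows are drawn exactly once.
  So (M2) holds with probability at least $9/10$.

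  Finally, delete every column that has a draw in a row with more than $\Delta$ draws in total.
  This ensures (M1) and preserves (M2).
  By Markov's inequality, a given column is deleted with probability at most $41(1+820p)/\Delta$, which is at most $1/120$ for large $\Delta$.
  So with probability at least $9/10$, at most $N_0/12$ columns are deleted.
  As $N_0/12>m$, all three properties hold with positive probability.
\end{proof}

For a set $Z$ of columns, let $I_Z$ be the set of rows $i$ such that $e_i$ is spanned by the columns outside $Z$.
Let $\mathcal Y$ be the uniform distribution on $\{x\mid Mx=0\}$.
Let $\mathcal N$ be the distribution that picks $i\in I_\emptyset$ uniformly, and then picks $x$ uniformly subject to $Mx=e_i$.

\begin{lemma}\label{lmm:indist}
  The set $I_\emptyset$ is nonempty.
  An algorithm that queries at most $m$ coordinates of $x$ satisfies $\Pr_{\mathcal N}[\mathrm{accept}]\geq\frac{9}{10}\Pr_{\mathcal Y}[\mathrm{accept}]$.
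\end{lemma}
\begin{proof}
  Let $|Z|\leq m$, and let $Y$ be the space of all $y$ such that $yM$ vanishes outside $Z$.
  By (M3), each $y\in Y$ has $|y|<m/20$.
  By duality, $i\notin I_Z$ iff some $y\in Y$ has $y_i\neq0$.
  In that case a uniform $y\in Y$ has $y_i\neq 0$ with probability at least $1/2$.
  Hence $|I_Z|\geq 9m/10$.

  Fix the random coins of the algorithm, and consider an accepting leaf of its decision tree with query set $Z$.
  For $i\in I_Z\subseteq I_\emptyset$, there is a vector $z$ that vanishes on $Z$ and satisfies $Mz=e_i$.
  Adding $z$ maps the kernel of $M$ onto $\{x\mid Mx=e_i\}$ without changing the queried coordinates.
  So, conditioned on $i$, this leaf is as likely under $\mathcal N$ as it is under $\mathcal Y$.
  Since $|I_Z|/|I_\emptyset|\geq9/10$, the claim follows by summing over leaves and averaging over coins.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lmm:lower}]
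  Apply Lemma~\ref{lmm:divisor} to $\bbB$, obtaining $\pi$, $Q$ and $T$.
  In case~(a), put $p=2$.
  Let $M$ be as in Lemma~\ref{lmm:matrix}.
  We first define a system of \textit{conditions} on $Q$-valued \textit{main variables}, together with an encoding of each $x\in\bbF_p^N$.
  The encoding will satisfy the system when $Mx=0$.
  When $Mx=e_i$, it will differ from every solution in more than $\gamma m$ main variables.

  \paragraph{Case (a):}
  We use the two-variable encoding of parity by Horn clauses; compare~\cite{BY}.
  The main variables are $\xi_{j,0}$ and $\xi_{j,1}$ for each column $j$.
  The encoding of $x$ sets $\xi_{j,a}=1$ iff $x_j=a$.
  For each $j$ we impose $\neg(\xi_{j,0}\wedge\xi_{j,1})$.
  For each row, with support $J$, each $a\in\bbF_2^J$ with sum zero, and each $j\in J$, we impose
  \[
    \bigwedge_{l\in J\setminus\{j\}}\xi_{l,a_l}\ \Rightarrow\ \xi_{j,a_j}.
  \]
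  These conditions hold for the encoding of $x$ if $Mx=0$.
  Suppose that $Mx=e_i$.
  Take any solution, and let $X=\{j\mid\xi_{j,x_j}=0\}$.
  If $X=\emptyset$, then row $i$ forces $\xi_{j,1-x_j}=1$ for some $j$, which is forbidden.
  If $0<|X|\leq\gamma m$, then by (M2) some row other than $i$ meets $X$ in a single column $j$.
  That row forces $\xi_{j,x_j}=1$, a contradiction.
  Hence $|X|>\gamma m$.

  \paragraph{Case (b):}
  The main variables are $\xi_1,\ldots,\xi_N$, and the conditions are the equations $M\xi=0$.
  Fix a nonzero $u\in Q$, and encode $x$ by $\xi_j=x_ju$.
  If $Mx=e_i$ and $\xi$ is a solution, then $M(\xi-xu)$ has exactly one nonzero entry.
  By (M2), $\xi-xu$ has more than $\gamma m$ nonzero entries.

  \paragraph{From conditions to $\caB$:}
  In both cases there are $O(m)$ conditions, and each main variable occurs in one of them.
  Each condition can be written as a conjunction of $O(1)$ constraints with relation $T$, using constants from $Q$ and $O(1)$ private auxiliary variables.
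  The auxiliary variables hold partial conjunctions or partial sums.

  Create an \textit{anchor} variable for each element of $B$, and replace each constant $q\in Q$ by the anchor of a fixed element of $\pi^{-1}(q)$.
  The relation $\widetilde T=\pi^{-1}(T)$ is a subuniverse of $\bbB^3$.
  We express it by the standard construction of~\cite{BKKR,Gei}.
  List its $\mu$ tuples as the rows of a matrix.
  The three columns are distinct non-constant elements of $B^\mu$.
  For each $T$-constraint take a copy of $\caB^\mu$.
  Identify its constant tuples with the corresponding anchors, and identify the three columns with the arguments of the constraint.
  If each anchor is mapped to its own element, then a homomorphism on this copy is an idempotent polymorphism, so the arguments take a value in $\widetilde T$.
  Conversely, each tuple of $\widetilde T$ is obtained from a projection.
  The resulting structure $\caI$ has $O(m)$ variables and $O(m)$ tuples.

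  Give each anchor the weight $1/(2|B|)$, and divide the remaining weight $1/2$ equally among the main variables.
  Each main variable then has weight at least $1/(80pm)$.
  Define a map $f_x$ as follows.
  Each anchor is mapped to its own element, and each main variable to a fixed $\pi$-preimage of its encoded value.
  The variables private to a condition are mapped according to a fixed function of the main variables of that condition.
  We choose this function so that all tuples made for the condition are satisfied whenever the condition holds.
  By (M1), a query to $f_x$ can be answered with at most $\Delta$ queries to $x$.

  If $Mx=0$, then $f_x$ is a homomorphism.
  Suppose that $Mx=e_i$, and put $\epsilon=\min\{1/(2|B|),\gamma/(80p)\}$.
  A homomorphism at distance less than $\epsilon$ from $f_x$ agrees with $f_x$ on the anchors.
  Applying $\pi$ to its values on the main variables therefore gives a solution of the system of conditions.
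  So it differs from $f_x$ on more than $\gamma m$ main variables, whose total weight exceeds $\epsilon$.
  This is a contradiction, and thus $f_x$ is $\epsilon$-far.

  A tester with at most $m/\Delta$ queries would accept with probability at least $2/3$ under $\mathcal Y$.
  By Lemma~\ref{lmm:indist}, it would accept with probability at least $3/5$ under $\mathcal N$, which is not allowed.
  Adding isolated variables of weight zero gives the bound $\Omega(n)$ for every large $n$.
\end{proof}

Lemmas~\ref{lmm:upper} and~\ref{lmm:lower} together prove Theorem~\ref{thr:main}.

\section{Structures with Lists and Structures without Near-Unanimity}\label{sec:examples}
It remains to prove the last two statements of the introduction.

\begin{proof}[Proof of Corollary~\ref{crl:list}]
  The polymorphisms of $\caH^L$ are the conservative polymorphisms of $\caH$.
  Suppose that $\caH^L$ is join-semidistributive, and let $a\neq b$.
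  Let $R$ be generated by $(a,a,a)$, $(b,b,a)$ and $(b,a,b)$.
  By Lemma~\ref{lmm:gate}, condition~\eqref{eq:closed} fails for $K=\{a\}$.
  So some polymorphism $t$ has $t(a,b,a)=t(a,a,b)=a$ and $t(a,b,b)\neq a$.
  Since $t$ is conservative, $t(a,b,b)=b$.

  Suppose instead that $\caH^L$ is not join-semidistributive.
  Take $\pi$ from Lemma~\ref{lmm:divisor}.
  Choose $a$ and $b$ with $\pi(a)=1$ and $\pi(b)=0$ in case~(a), and with $\pi(a)=0\neq\pi(b)$ in case~(b).
  In both cases $\pi^{-1}(T)$ contains $(a,a,a)$, $(b,a,b)$ and $(a,b,b)$, but not $(a,a,b)$.
  An operation $t$ as in the statement maps the first three triples to the fourth, so it is not a polymorphism of $\caH^L$.
  Now apply Theorem~\ref{thr:main}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:example}]
  For Boolean operations $\alpha$ and $\beta$, let $(\alpha,\beta)$ act as $\alpha$ on first bits and as $\beta$ on second bits.
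  It is a polymorphism provided that $\alpha=1$ forces every argument on which $\beta$ depends to have first bit $1$.
  Hence the following operations are polymorphisms, and substitution shows that they satisfy~\eqref{eq:chain}:
  \begin{align*}
    d_0&=(x,\ x), & d_1&=(x\wedge(\neg y\vee z),\ x), & d_2&=(x\wedge y\wedge z,\ x),\\
    d_3&=(x\wedge y\wedge z,\ \mathrm{maj}(x,\neg y,z)), & d_4&=((x\vee y)\wedge z,\ z), & d_5&=(z,\ z).
  \end{align*}
  Now suppose that $t$ is a near-unanimity polymorphism of arity $k$.
  Impose the relation on $(x^i,y^{i-1},y^i)$ for $i=1,\ldots,k$.
  For $1\le j\le k$, let $h_j$ be the solution with $x^j=(0,0)$, with $x^i=(1,0)$ for $i\neq j$, with $y^i=(0,0)$ for $i<j$, and with $y^i=(0,1)$ for $i\geq j$.
  Then $t(h_1,\ldots,h_k)$ sends every $x^i$ to $(1,0)$, $y^0$ to $(0,0)$ and $y^k$ to $(0,1)$.
  No solution does this.
\end{proof}

\end{document}
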